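# Learning DNF Formulas from a Single Glauber Trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that DNF formulas can be learned in polynomial time by passively watching the Glauber dynamics of a bounded-degree Markov random field, at any fixed temperature. Learning DNF from a random walk was previously known for product distributions. For Markov random fields, the known result covers juntas and assumes rapid mixing. Our algorithm uses one trajectory with an arbitrary starting state, makes no queries, and is not told the model. From polynomially many labels it constructs a classifier that is correct on all but an $\varepsilon$ fraction of the trajectory, however long the trajectory is. If the chain mixes in polynomial time, a trajectory of polynomial length also gives accuracy under the stationary distribution. The method adapts the Digital Twin Test from statistical genetics: while the neighbors of a group of sites stay still, the dynamics runs a randomized experiment on that group.

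## 1 Introduction

Whether formulas in disjunctive normal form (DNF) can be learned efficiently has been a central question since Valiant introduced his model of learning [1]. No polynomial-time algorithm is known from independent examples, even uniform ones. Jackson [2] gave one for a learner who may query the formula at inputs of its choice. Bshouty, Mossel, O'Donnell and Servedio [3] then showed that it suffices to watch the labels along a random walk on the hypercube.

The coordinates of that walk evolve independently, whereas the parts of most evolving systems interact. Kanade and Mossel [4] therefore proposed replacing the uniform distribution by a Markov random field and the walk by its Glauber dynamics. They learned functions of $O(\log n)$ variables, called *juntas*, from a rapidly mixing chain. To our knowledge, the extension of the DNF theorem has remained open, even at high temperature. The Fourier basis behind [3] no longer diagonalizes the dynamics, and at low temperature the chain may never approach equilibrium while we watch it.

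We address this problem with an idea from genetics. Bates, Sesia, Sabatti and Candès [5] treat meiosis as a randomized experiment, comparing each offspring with *digital twins* that differ from it only in a chosen region. They also condition on the states at the ends of each region, which separates the randomness used to test different regions. Glauber dynamics admits the same construction, and we use it to search for interactions among logarithmically many variables.

### 1.1 Our contribution

We consider reversible single-site dynamics on graphs of bounded degree, with flip rates bounded below. Our results have three parts.

1. **Learning DNF by observation.** We give a polynomial-time learner for every such dynamics (Theorem 1). The graph and the rates may be unknown. Decision trees are a special case.
2. **A method for discovering interactions.** For any bounded response, the *Twin Sieve* finds every noticeable interaction among at most $k$ sites in time $2^{O(k)}\mathrm{poly}(n)$ (Theorem 2). Exhaustive search would examine about $\binom nk$ groups.
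3. **Guarantees without mixing.** The identities that we need hold approximately along any trajectory of polynomial length. We require neither a spectral gap nor a single sample from equilibrium.

### 1.2 Walks, queries, and dependence in the literature

The closest earlier works are [3] and [4], together with the extension of [3] to product distributions by Jackson and Wimmer [6]. Other polynomial-time results use different kinds of access. Kalai, Samorodnitsky and Teng [7] learn DNF under randomly perturbed product distributions. Heidari and Khardon [8] use membership queries under tree-structured Bayesian networks with weak dependence. Chandrasekaran and Klivans [9] learn juntas under Markov random fields with perturbed external fields, by testing each variable given its neighbors.

When single-site conditional probabilities are bounded below, enumerating short terms learns polynomial-size DNF in time $n^{O(\log n)}$; see [10]. Recent low-degree algorithms learn constant-depth circuits under high-temperature graphical models [11, 12], also in quasipolynomial time.

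We borrow several ideas. The twin construction and the conditioning on boundaries come from [5], which builds on the conditional randomization test [13]. Our level-by-level search follows the Bounded Sieve of [3]. Under product distributions, the fact that a DNF is determined by its large low-order coefficients is due to [7] and Feldman [14], and our clipped updates follow [14, 15].

Time windows with prescribed local update patterns have been used to learn the *graph* of a model from its dynamics [16, 17]. That a slowly mixing chain still satisfies local equilibrium relations is the theme of [18]. Finally, we use two standard estimates, which we reprove: a Feynman–Kac bound [19] and a power series bound for local generators [20].

## 2 Learning in the trajectory design

### 2.1 Setting

A state is a vector $x\in\{-1,1\}^n$. We write $x^J$ for $x$ with the sites in $J$ flipped, $\chi_S(x)=\prod_{i\in S}x_i$, and $\|u\|$ for the supremum norm. A *cell on $S$* is a set $\{x:x_S=z\}$. An *$s$-term DNF* is the indicator $f$ of a union of at most $s$ cells, called its terms.

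Given a graph on the sites, $\bar S$ denotes $S$ together with its neighbors, and $\partial S=\bar S\setminus S$.

**Definition 1 (Local dynamics).** Let $d\ge1$ and $0<\delta\le1$. A *$(d,\delta)$-local dynamics* is a continuous-time Markov chain $(X_t)$ in which site $i$ flips at rate $c_i(x)\in[\delta,1]$. The rate $c_i$ depends only on site $i$ and its neighbors in a graph of maximum degree at most $d$. The dynamics is *reversible* if some distribution $\mu$ satisfies $\mu(x)c_i(x)=\mu(x^i)c_i(x^i)$ for all $x$ and $i$.

Glauber dynamics is the case $c_i(x)=\mu(-x_i\mid x_{-i})$. It satisfies the definition for every bounded-degree field with bounded interactions, as does Metropolis dynamics. A discrete-time chain that updates a uniformly random site can be put in this form by attaching independent exponential waiting times to its steps.

The generator is $L=\sum_iL_i$, where
$$L_iu(x)=c_i(x)\,[u(x^i)-u(x)].$$
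The inverse of its spectral gap is the relaxation time $t_{\rm rel}$. For an integer $T$, the *occupation measure* $\nu$ of the trajectory is given by
$$\nu(u)=\frac1T\int_0^Tu(X_t)\,dt.$$
We count arithmetic operations on real numbers at unit cost.

### 2.2 Establishing learnability

Our main result is the following. All proofs are in the appendices.

**Theorem 1 (DNF is learnable from one trajectory).** *Fix $d$ and $\delta$. There are an algorithm and a polynomial $p=p(n,s,1/\varepsilon,\log(1/\zeta))$ with the following property. Take any reversible $(d,\delta)$-local dynamics, any starting state, any $s$-term DNF $f$, and any $T\ge p$.*

*The algorithm is given neither the graph nor the rates. It reads portions of $(X_t)_{t\le T}$ of total duration at most $p$, and at most $p$ labels $f(X_t)$, at times drawn independently of the trajectory. With probability at least $1-\zeta$, it stops within $p$ steps and returns a classifier $h$, computable in time $p$, such that:*

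1. *$\nu(h\ne f)\le\varepsilon$;*
2. *if $T\ge p\,t_{\rm rel}$, then also $\mu(h\neq f)\le\varepsilon$.*

The second statement is the direct extension of [3] to chains that mix in polynomial time. The first needs no mixing. Since $p$ does not depend on $T$, it says that a fixed budget of labels suffices to label almost all of an arbitrarily long trajectory.

Until Appendix B we treat the graph and rates as known, and we observe the trajectory up to time $T+1$.

### 2.3 The randomness in the dynamics

The occupation measure can be far from $\mu$. Nevertheless, the two nearly agree on the following functions.

**Definition 2 (Balanced function).** A function $V$ is *$M$-balanced* if $V=\sum_iL_iw_i$ for some functions $w_i$ with $\|w_i\|\le M$.

**Lemma 1 (Balanced functions average to zero).** *For a reversible local dynamics, any starting state, and any fixed $M$-balanced $V$,*
$$P(|\nu(V)|>\xi)\le 2(2/\delta)^n\exp\!\left(-\frac{T\xi^2}{8nM^2}\right).$$
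*If instead $\|V\|\le1$ and $\mu(V)=0$, the same bound holds with $4t_{\rm rel}$ in place of $8nM^2$.*

We need two families of balanced functions. Define $\rho_\emptyset=1$ and
$$\rho_J(x)=\rho_{J\setminus\{j\}}(x^j)\,\frac{c_j(x)}{c_j(x^j)},\qquad j=\max J.$$
Then $\rho_J$ depends only on $x_{\bar J}$ and lies in $[\delta^{|J|},\delta^{-|J|}]$. For a reversible dynamics it equals $\mu(x^J)/\mu(x)$. Next, let
$$P^R_t=\exp\Big(t\sum_{i\notin\bar R}L_i\Big)$$
be the transition operator of the dynamics with $\bar R$ held fixed.

**Lemma 2 (Local equilibrium identities).** *For any local dynamics and any functions $u,v$:*

*(a) the function $u(x^J)-u(x)\rho_J(x)$ is $\delta^{-|J|}\|u\|$-balanced;*

*(b) the function $u\,P^R_tv-v\,P^R_tu$ is $t\|u\|\|v\|$-balanced.*

In words, inside a time average we may change variables on a few sites, and we may treat $P_t^R$ as self-adjoint.

## 3 Localizing interactions

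### 3.1 Interaction effects

Let $r:\{-1,1\}^n\to[-1,1]$ be a response that we can observe along the trajectory. Its factorial contrast on a group $S$ is
$$D_Sr(x)=2^{-|S|}\sum_{J\subseteq S}(\chi_Sr)(x^J).$$
This function is bounded by one and does not depend on $x_S$. For disjoint $R$ and $Q$ we have $D_{R\cup Q}=D_QD_R$. The *effect* of $S$ is
$$e_r(S)=\max_z\big|\nu(1\{x_S=z\}\,D_Sr)\big|.$$
It describes how the response would change if we set the sites of $S$ by hand. We wish to find all $S$ with $|S|\le k$ and $e_r(S)\ge\eta$, where $k\ge1$ and $0<\eta\le1$.

Throughout, we set
$$\tau=\frac1{4d},\qquad B=2^{(d+1)k}\Big(\frac{4d}{\delta}\Big)^{2k},\qquad \gamma=\frac{\eta}{2B},\qquad \xi=\frac{\gamma^2}{16}.$$
We write $u\simeq v$ when $u-v$ is $B$-balanced.

### 3.2 The local twin experiment

A *window* is a piece of the trajectory of duration $2\tau$, which we index by $[0,2\tau]$. Fix a group $R$ with $|R|\le k$. Let $E_R$ be the event that, during the window, no site of $\partial R$ flips and each site of $R$ flips at most once. On this event, let $J\subseteq R$ be the set of sites that flip, and let $t_i$ be their flip times. Give the window the weight
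$$\Lambda_R=1_{E_R}\;2^{-|R|}\exp\Big(\int_0^{2\tau}\sum_{i\in\bar R}c_i(X_t)\,dt\Big)\prod_{i\in J}\frac1{2\tau\,c_i(X_{t_i-})}.$$

**Proposition 1 (A still boundary gives a randomized experiment).** *Let $Y$ have law $P^R_{2\tau}(x,\cdot)$. For every function $u$,*
$$E_x[\Lambda_R\,u(X_{2\tau})]=2^{-|R|}\sum_{J\subseteq R}E\,u(Y^J).$$

The states $Y^J$ are local digital twins: they agree outside $R$ and take every possible value on $R$. After weighting, the observed endpoint is a uniformly chosen twin.

We summarize this experiment by the function $G_R=P^R_\tau D_Rr$, and we call $\nu(G_R^2)$ the *score* of $R$. To estimate the score, we compare the two ends of a window through the statistic
$$Z_R=\Big(2^{-|R|}\sum_{J\subseteq R}\rho_J(X_0)\Big)\,\Lambda_R\,(\chi_Rr)(X_0)\,(\chi_Rr)(X_{2\tau}).$$
Let $z_R(x)=E_xZ_R$.

**Proposition 2 (Scores are observable).** *We have $|Z_R|\le B$ and $z_R\simeq G_R^2$.*

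For the uniform walk in equilibrium, with no edges and $c_i=1/2$, the score is $\sum_{S\supseteq R}e^{-2\tau|S\setminus R|}\hat r(S)^2$. Up to normalization, this is the quantity used in [3].

### 3.3 Power and the number of discoveries

A search that adds one site at a time needs two properties. First, every subgroup of an interacting group must have a noticeable score.

**Proposition 3 (Subgroups inherit effects).** *Let $R\subseteq S$, $|S|\le k$ and $z\in\{-1,1\}^S$. There is a function $\varphi$ with $\|\varphi\|\le B$ such that*
$$1\{x_S=z\}\,D_Sr\simeq\varphi\,G_R.$$
*There is also a function $\psi$ of $x_{\bar S}$, with $\|\psi\|\le\delta^{-k}$, such that $1\{x_S=z\}\,D_Sr\simeq\psi\,r$.*

Second, few groups may have a noticeable score. This fails for ordinary correlations, since at low temperature every site can be correlated with the response. It holds for scores because different twin experiments use separate randomness.

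**Proposition 4 (Few groups have large scores).** *For every state $x$, we have $\sum_{|R|\le k}G_R(x)^2\le B$.*

### 3.4 The Twin Sieve

Each estimate below is an average over fresh windows whose starting times are independent and uniform on $[0,T]$.

**Algorithm 1: The Twin Sieve**

1. Set $\mathcal S_0=\{\emptyset\}$.
2. For $j=1,\dots,k$, consider each $R$ obtained by adding one site to a member of $\mathcal S_{j-1}$. Put $R$ in $\mathcal S_j$ if the sample average of $Z_R$ is at least $3\gamma^2/4$.
3. Return $\mathcal S=\bigcup_j\mathcal S_j$.

Call the trajectory *regular for $r$* if two conditions hold:

- Each relation $u\simeq v$ in Propositions 2 and 3 satisfies $|\nu(u)-\nu(v)|\le\xi$.
- For each $|R|\le k$, the average of $Z_R$ over all starting times in $[0,T]$ is within $\xi$ of $\nu(z_R)$.

**Theorem 2 (The Twin Sieve finds all interactions).** *For a reversible local dynamics and any fixed $r$, the trajectory is regular for $r$ except with probability at most*
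$$8(10/\delta)^n\exp\!\big(-T\xi^2/(8nB^2)\big).$$
*On a regular trajectory, with probability at least $1-\zeta$ over the windows, Algorithm 1 returns at most $1+2B/\gamma^2$ groups, including every $S$ with $|S|\le k$ and $e_r(S)\ge\eta$. It uses $\mathrm{poly}(n,B,1/\eta,\log(1/\zeta))$ windows.*

## 4 From interactions to a classifier

Forcing a term to hold makes $f$ equal to one, whatever the other sites do. A predictor with the same low-order effects as $f$ must respond to this intervention in the same way. To make this precise, set
$$k=\Big\lceil\frac{\log(16s/\varepsilon)}{\log(1+\delta)}\Big\rceil,\qquad\eta=\frac{\varepsilon}{8s\,3^k}.$$

**Proposition 5 (Effects determine a DNF).** *Let $\nu$ be any distribution under which each cell on $k$ sites has mass at most $\varepsilon/(8s)$. Let $f$ be an $s$-term DNF and let $g$ take values in $[0,1]$. If $e_{f-g}(S)<\eta$ for all $|S|\le k$, then $h=1\{g\ge1/2\}$ satisfies $\nu(h\ne f)\le\varepsilon$.*

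The learner therefore corrects its predictor until the residual has no effects left.

**Algorithm 2: Learning with the Twin Sieve**

Start from $g=0$ and repeat the following at most $\lfloor4/\gamma^2\rfloor+1$ times.

1. Run Algorithm 1 on $r=f-g$.
2. For each returned group $S$ and each cell $C$ on $\bar S$, estimate $\nu(1_Cr)$ to within $\gamma/4$.
3. If all estimates are smaller than $3\gamma/4$ in absolute value, return $h=1\{g\ge1/2\}$.
4. Otherwise, choose a cell $C$ whose estimate reaches this threshold. Add $\pm(\gamma/2)1_C$ to $g$, using the sign of the estimate, and clip $g$ to $[0,1]$.

For fixed $d$ and $\delta$, both $B$ and $1/\gamma$ are polynomial in $s/\varepsilon$, with exponent $O((d+\log(1/\delta))/\delta)$. Algorithm 2, preceded by the rate estimation of Appendix B, is the algorithm of Theorem 1.

## 5 Discussion

We have extended random-walk learning of DNF from independent coordinates to interacting ones, with no restriction to high temperature. The learner never intervenes, because the dynamics performs each local experiment that it needs with inverse-polynomial probability.

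The result has three limitations. First, it requires reversibility, bounded degree and rates bounded below, so it does not cover dense graphs or hard constraints. Second, without mixing, the guarantee concerns the observed trajectory and says nothing about phases that the chain has yet to visit. Third, the degree of the polynomial is large and grows as $\delta$ decreases. We have not evaluated the method empirically.

## References

[1] L. Valiant. A theory of the learnable. *Commun. ACM*, 1984.

[2] J. Jackson. An efficient membership-query algorithm for learning DNF with respect to the uniform distribution. *J. Comput. Syst. Sci.*, 1997.

[3] N. Bshouty, E. Mossel, R. O'Donnell and R. Servedio. Learning DNF from random walks. *J. Comput. Syst. Sci.*, 2005.

[4] V. Kanade and E. Mossel. MCMC learning. *COLT*, 2015.

[5] S. Bates, M. Sesia, C. Sabatti and E. Candès. Causal inference in genetic trio studies. arXiv:2002.09644, 2020.

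[6] J. Jackson and K. Wimmer. New results for random walk learning. *J. Mach. Learn. Res.*, 2014.

[7] A. Kalai, A. Samorodnitsky and S.-H. Teng. Learning and smoothed analysis. *FOCS*, 2009.

[8] M. Heidari and R. Khardon. Learning DNF through generalized Fourier representations. arXiv:2506.01075, 2025.

[9] G. Chandrasekaran and A. Klivans. Learning juntas under Markov random fields. arXiv:2506.00764, 2025.

[10] P. Awasthi, V. Feldman and V. Kanade. Learning using local membership queries. *COLT*, 2013.

[11] G. Chandrasekaran, J. Gaitonde, A. Moitra and A. Vasilyan. Low-degree learning from localization schemes. arXiv:2604.06109, 2026.

[12] W. Feng, X. Yang, Y. Yu and Y. Zhang. Learning $\mathsf{AC}^0$ under locally sampleable graphical models. arXiv:2607.08303, 2026.

[13] E. Candès, Y. Fan, L. Janson and J. Lv. Panning for gold: model-X knockoffs for high-dimensional controlled variable selection. *J. R. Stat. Soc. B*, 2018.

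[14] V. Feldman. Learning DNF expressions from Fourier spectrum. *COLT*, 2012.

[15] L. Trevisan, M. Tulsiani and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. *CCC*, 2009.

[16] G. Bresler, D. Gamarnik and D. Shah. Learning graphical models from the Glauber dynamics. *IEEE Trans. Inf. Theory*, 2018.

[17] J. Gaitonde, A. Moitra and E. Mossel. Bypassing the noisy parity barrier: learning higher-order Markov random fields from dynamics. *STOC*, 2025.

[18] K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman and D. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. *FOCS*, 2024.

[19] C. Kipnis and C. Landim. *Scaling Limits of Interacting Particle Systems*. Springer, 1999.

[20] D. Robinson. Statistical mechanics of quantum spin systems II. *Commun. Math. Phys.*, 1968.

[21] G. Bresler, E. Mossel and A. Sly. Reconstruction of Markov random fields from samples: some observations and algorithms. *SIAM J. Comput.*, 2013.

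## Appendix A: Proofs

We begin with the two lemmas. Reversibility enters the argument only through the first.

**Proof of Lemma 1.** Let $\mathcal E_i(\phi)=\frac12\mu\big(c_i(\phi(x^i)-\phi(x))^2\big)$ and $\mathcal E=\sum_i\mathcal E_i$. By detailed balance, $L$ is self-adjoint in $L^2(\mu)$ and $\mathcal E(\phi)=-\mu(\phi L\phi)$. Suppose that
$$|\mu(V\phi^2)|\le A\sqrt{\mathcal E(\phi)}\quad\text{whenever }\mu(\phi^2)=1.\tag{1}$$
Then the largest eigenvalue of $L+\beta V$ is at most $\sup_{y\ge0}(|\beta|A\sqrt y-y)=\beta^2A^2/4$. By the Feynman–Kac formula and positivity,
$$E_xe^{\beta T\nu(V)}=(e^{T(L+\beta V)}1)(x)\le\frac{\mu(e^{T(L+\beta V)}1)}{\mu(x)}\le\frac{e^{T\beta^2A^2/4}}{\mu(x)}.$$
Adjacent states have probability ratio at least $\delta$, so $\mu(x)\ge(\delta/2)^n$. Markov's inequality with $\beta=\pm2\xi/A^2$ gives
$$P(|\nu(V)|>\xi)\le2(2/\delta)^ne^{-T\xi^2/A^2}.$$

It remains to verify (1). If $\|w\|\le M$, detailed balance and Cauchy–Schwarz give
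$$|\mu(\phi^2L_iw)|=\tfrac12\big|\mu\big(c_i\,[w(x^i)-w(x)]\,[\phi(x^i)^2-\phi(x)^2]\big)\big|\le2M\sqrt{2\mathcal E_i(\phi)},$$
because $\mu\big(c_i(\phi(x^i)+\phi(x))^2\big)\le4$. Summing over $i$ proves (1) with $A^2=8nM^2$ for balanced $V$.

If $\|V\|\le1$ and $\mu(V)=0$, then
$$|\mu(V\phi^2)|=\big|\mu\big(V(\phi-\mu(\phi))(\phi+\mu(\phi))\big)\big|\le2\sqrt{\mathrm{Var}_\mu\phi}\le2\sqrt{t_{\rm rel}\,\mathcal E(\phi)}.\qquad\square$$

**Proof of Lemma 2.** (a) For any function $w$, direct substitution shows that
$$w(x^j)-w(x)\frac{c_j(x)}{c_j(x^j)}=L_j\tilde w(x),\qquad\text{where }\tilde w(x)=\frac{w(x)}{c_j(x^j)}.$$
Let $J_m$ consist of the $m$ smallest elements of $J$, and put $v_m(x)=u(x^{J\setminus J_m})\rho_{J_m}(x)$. Apply the identity with $j=\max J_{m+1}$ and $w(x)=v_m(x^j)$. It gives $v_m-v_{m+1}=L_j\tilde w$ with $\|\tilde w\|\le\delta^{-m-1}\|u\|$. Now sum over $m$, noting that each site $j$ occurs once.

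(b) For any functions $a$ and $b$, we have $aL_ib-bL_ia=L_iw$ with $w(x)=a(x^i)b(x)$. Take $a_y=P^R_{t-y}u$ and $b_y=P^R_yv$. Then
$$uP^R_tv-vP_t^Ru=\int_0^t\frac{d}{dy}(a_yb_y)\,dy=\sum_{i\notin\bar R}\int_0^t(a_yL_ib_y-b_yL_ia_y)\,dy.$$
The claim follows because $\|a_y\|\le\|u\|$ and $\|b_y\|\le\|v\|$. $\square$

We next prove the four properties of the twin experiment.

**Proof of Proposition 1.** A path that starts at $x$ and flips sites $i_1,\dots,i_m$ at times $y_1<\dots<y_m$ has density
$$\prod_{l=1}^m c_{i_l}(X_{y_l-})\;\exp\Big(-\int_0^{2\tau}\sum_ic_i(X_t)\,dt\Big).$$
On $E_R$, multiplication by $\Lambda_R$ cancels all factors belonging to sites of $\bar R$ and replaces them by $2^{-|R|}(2\tau)^{-|J|}$.

The rates of the other sites do not involve $x_R$, and $x_{\partial R}$ is constant. The remaining factors are therefore the path density of the dynamics with $\bar R$ held fixed. They do not depend on $J$ or on its flip times. Integrating these times over $[0,2\tau]^J$ and summing over $J$ gives the result. $\square$

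**Proof of Proposition 2.** Since $2\tau(d+1)\le1$, we have $\Lambda_R\le(ed/\delta)^k$. Hence $|Z_R|\le(ed/\delta^2)^k\le B$.

Let $u=D_Rr$ and $H=P^R_{2\tau}u=P_\tau^RG_R$. Neither function depends on $x_R$. Proposition 1, applied to $\chi_Rr$, gives
$$z_R=2^{-|R|}\sum_{J\subseteq R}\rho_J\,\chi_R\,r\,H.$$
On the other hand,
$$u(x)H(x)=2^{-|R|}\sum_{J\subseteq R}(\chi_RrH)(x^J).$$
By Lemma 2(a), $z_R-uH$ is $\delta^{-k}$-balanced. By Lemma 2(b), the function $uH-G_R^2=uP^R_\tau G_R-G_RP^R_\tau u$ is $\tau$-balanced. Finally, $\delta^{-k}+\tau\le B$. $\square$

**Proof of Proposition 3.** Let $Q=S\setminus R$ and $u=D_Rr$. For $J\subseteq Q$, put $v_J=1\{x_S=z^J\}\,\chi_Q\,u$. Then
$$1\{x_S=z\}\,D_Sr(x)=2^{-|Q|}\sum_{J\subseteq Q}v_J(x^J).$$
By Lemma 2(a), this differs from $\psi_Ru$ by a $\delta^{-k}$-balanced function, where
$$\psi_R=2^{-|Q|}\sum_{J\subseteq Q}1\{x_S=z^J\}\,\chi_Q\,\rho_J.$$
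The function $\psi_R$ depends only on $x_{\bar S}$, and $\|\psi_R\|\le\delta^{-k}$. Taking $R=\emptyset$ proves the second claim.

For the first claim, we run the dynamics backward on $\psi_R$. Let $L^R=\sum_{i\notin\bar R}L_i$ and $\varphi=e^{-\tau L^R}\psi_R$. The operator $L_i$ annihilates functions that do not depend on $x_i$. On other functions, it at most doubles the norm and adds at most $d$ relevant sites. With $m=(d+1)k$, it follows that
$$\|(L^R)^j\psi_R\|\le2^j\,\|\psi_R\|\prod_{l=0}^{j-1}(m+ld).$$
Summing the exponential series by the binomial theorem, we obtain
$$\|\varphi\|\le(1-2d\tau)^{-m/d}\|\psi_R\|\le(4/\delta)^k.$$
By Lemma 2(b), the function $\psi_Ru-\varphi G_R=uP_\tau^R\varphi-\varphi P_\tau^Ru$ is $\tau(4/\delta)^k$-balanced. Since $\delta^{-k}+\tau(4/\delta)^k\le B$, the claim follows. $\square$

**Proof of Proposition 4.** Construct the chain on $[0,\tau]$, started at $x$, from independent rate-one Poisson clocks, one for each site. Each ring carries an independent uniform mark, and site $i$ flips at a ring if the mark is at most its current rate.

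Let $A_i$ be the event that clock $i$ never rings. Let $F_i$ be the event that it rings exactly once, with a mark of at most $\delta$. Then $P(A_i)=e^{-\tau}$ and $P(F_i)=\tau\delta e^{-\tau}$. Site $i$ keeps its value on $A_i$ and flips exactly once on $F_i$. Define
$$\Xi_R=\prod_{i\in R}\frac{x_i}2\Big(\frac{1_{A_i}}{P(A_i)}-\frac{1_{F_i}}{P(F_i)}\Big)\prod_{j\in\partial R}\frac{1_{A_j}}{P(A_j)}.$$
When no clock in $\partial R$ rings, the sites outside $\bar R$ evolve according to $P^R_t$, independently of the clocks in $R$. Expanding the first product therefore gives
$$E[r(X_\tau)\,\Xi_R]=P^R_\tau D_Rr(x)=G_R(x).$$

If some $i\in R'$ lies outside $\bar R$, then clock $i$ enters $\Xi_R\Xi_{R'}$ through a single centered factor, so $E[\Xi_R\Xi_{R'}]=0$. Each row of the Gram matrix of $(\Xi_R)_{|R|\le k}$ thus has at most $2^{(d+1)k}$ nonzero entries. Moreover,
$$|\Xi_R|\le e^{\tau(d+1)k}(2\tau\delta)^{-k}\le(4d/\delta)^k.$$
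The Gram matrix therefore has operator norm at most $B$. Writing $W=\sum_RG_R(x)^2$, Cauchy–Schwarz gives
$$W=E\Big[r(X_\tau)\sum_RG_R(x)\,\Xi_R\Big]\le\sqrt{BW}.\qquad\square$$

**Proof of Theorem 2.** There are at most $5^n$ triples $(R,S,z)$, and hence at most $3\cdot5^n$ relations in the first regularity condition. Lemma 1 applies to each with $M=B$.

For the second condition, let $\Delta_t$ be the value of $Z_R$ on the window starting at $t$, minus $z_R(X_t)$. Let $m=T/(2\tau)=2dT$. For each offset $a\in[0,2\tau)$, the variables $\Delta_{a+2\tau j}$, $0\le j<m$, are martingale differences with conditional range at most $2B$. By Hoeffding's lemma, their average has moment generating function at most $\exp(\beta^2B^2/(2m))$.

By Jensen's inequality over $a$, the same bound holds for $T^{-1}\int_0^T\Delta_t\,dt$. This average therefore exceeds $\xi$ in absolute value with probability at most $2e^{-T\xi^2/B^2}$. A union bound proves the first assertion.

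Now fix a regular trajectory. The mean of $Z_R$ over a uniformly placed window is within $2\xi=\gamma^2/8$ of the score. By Hoeffding's inequality, $O(B^2\gamma^{-4}\log(1/\zeta'))$ fresh windows estimate the score to within $\gamma^2/4$, except with probability $\zeta'$.

As long as all estimates are this accurate, every retained nonempty group has score at least $\gamma^2/2$. By Proposition 4 there are at most $2B/\gamma^2$ such groups. At most $n(1+2B/\gamma^2)$ estimates are then made, and we take $\zeta'$ to be $\zeta$ divided by this number.

Finally, suppose that $|S|\le k$ and $e_r(S)\ge\eta$. For each $R\subseteq S$, Proposition 3 and regularity give
$$\eta/2\le\eta-\xi\le|\nu(\varphi G_R)|\le B\sqrt{\nu(G_R^2)}.$$
Every subset of $S$ thus has score at least $\gamma^2$. By induction on size, all of them are retained. $\square$

We now turn to the learner.

**Proof of Proposition 5.** Let $r=f-g$. Consider a term $C=\{x_A=a\}$ with $|A|\le k$, and let $x\leftarrow a$ denote $x$ with $x_A$ overwritten by $a$. For a single site,
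$$r(x\leftarrow a_i)=r(x)+2a_i\,1\{x_i=-a_i\}\,D_{\{i\}}r(x).$$
Applying this at each site of $A$ gives
$$r(x\leftarrow a)=\sum_{S\subseteq A}2^{|S|}\chi_S(a)\,1\{x_S=-a_S\}\,D_Sr(x).$$
Since $f(x\leftarrow a)=1$, the left side equals $1-g(x\leftarrow a)$. This is nonnegative everywhere and equals $1-g(x)$ on $C$. Therefore
$$\nu(1_C(1-g))\le\sum_{S\subseteq A}2^{|S|}e_r(S)\le3^k\eta=\frac{\varepsilon}{8s}.$$
A longer term satisfies the same bound, because it lies inside a cell on $k$ sites. Summing over the terms gives $\nu(f(1-g))\le\varepsilon/8$.

We also have $|f-g|=2f(1-g)-r$ and $|\nu(r)|=e_r(\emptyset)<\eta$. Hence $\nu(|f-g|)\le\varepsilon/2$. The result follows because $h\ne f$ implies $|f-g|\ge1/2$. $\square$

**Proof of Theorem 1, part 1, for known rates.** Let $\mathcal G$ be the set of functions obtainable from $0$ by at most $\lfloor4/\gamma^2\rfloor+1$ clipped updates, using arbitrary cells and signs. This set does not depend on the trajectory or the rates, and $\log|\mathcal G|=O(n/\gamma^2)$. By Theorem 2 and a union bound, once $T$ exceeds a polynomial, the trajectory is regular for all $f-g$, $g\in\mathcal G$, with probability at least $1-\zeta/8$.

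For a cell $C$ on a set $S$, we have $\sum_{J\subseteq S}1_C(x^J)=1$. By Lemma 2(a),
$$1-1_C\sum_{J\subseteq S}\rho_J\quad\text{is }(2/\delta)^{|S|}\text{-balanced}.\tag{2}$$
When $|S|=k$, the sum in (2) is at least $(1+\delta)^k$. Lemma 1 then shows that, with probability at least $1-\zeta/8$, every cell on $k$ sites has mass at most $2(1+\delta)^{-k}\le\varepsilon/(8s)$.

Fix a trajectory with both properties. Polynomially many windows make all estimates in all rounds accurate with probability at least $1-\zeta/8$. In that case each update has the correct sign and satisfies $|\nu(1_Cr)|\ge\gamma/2$. Clipping cannot increase $|f-g|$, so the update decreases $\nu(r^2)$ by at least
$$2\cdot\frac\gamma2\cdot\frac\gamma2-\frac{\gamma^2}4=\frac{\gamma^2}4.$$
Initially $\nu(r^2)\le1$, so the algorithm returns within the allotted rounds.

Suppose that in the last round some $S$ with $|S|\le k$ had $e_r(S)\ge\eta$. The sieve would return $S$. Proposition 3 and regularity would give $|\nu(\psi r)|\ge\eta/2$. The function $\psi$ is a combination of indicators of cells on $\bar S$, with total absolute weight at most $2^{(d+1)k}\delta^{-k}\le B$. One of these cells would therefore have $|\nu(1_Cr)|\ge\gamma$, and the algorithm would not have returned. So no such $S$ exists, and Proposition 5 gives $\nu(h\ne f)\le\varepsilon$.

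The number of flips in a window is dominated by a Poisson variable of mean $n/2$. With probability at least $1-\zeta/8$, all windows used therefore have polynomial size, and the running time is polynomial. All window positions can be drawn in advance. $\square$

## Appendix B: Estimating the dynamics

We now remove the assumption that the dynamics is known. The neighborhood search below is in the spirit of [21].

**Lemma 3 (Rates can be estimated).** *Fix $d$ and $\delta$, and consider a reversible $(d,\delta)$-local dynamics. From an unlabeled trajectory of length $T_0=\mathrm{poly}(n,1/\alpha,\log(1/\zeta))$, one can compute in polynomial time, with probability at least $1-\zeta$, a graph and $(d,\delta)$-local rates $\hat c_i$ such that $\|\hat c_i-c_i\|\le\alpha$ for all $i$.*

**Proof.** Let $\nu_0$ be the occupation measure of this trajectory, and put $\alpha_0=\alpha/(6d+1)$. By (2) and Lemma 1, with high probability every cell $C$ on at most $2d+1$ sites has
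$$\nu_0(C)\ge\kappa:=\tfrac12(\delta/2)^{2d+1}.$$

Let $N_{i,C}$ count the flips of site $i$ made from a state in $C$. This counting process has intensity $c_i1_C\le1$. Its exponential martingale gives, for $0<y\le1$,
$$P\big(|N_{i,C}-T_0\,\nu_0(c_i1_C)|>T_0y\big)\le2e^{-T_0y^2/4}.$$
For $|A|\le2d+1$, define $\bar c_{i,A}(x)=N_{i,C}/(T_0\nu_0(C))$, where $C$ is the cell on $A$ containing $x$. Taking $y=\kappa\alpha_0$ and a union bound, we may assume that each $\bar c_{i,A}(x)$ is within $\alpha_0$ of the conditional mean $\nu_0(c_i\mid C)$.

Say that a set $A\ni i$ with $|A|\le d+1$ *passes* if $\|\bar c_{i,A}-\bar c_{i,A\cup A'}\|\le2\alpha_0$ for all $|A'|\le d$. The true closed neighborhood of $i$ passes. If $A$ passes, taking $A'$ to be the true neighbors gives $\|\bar c_{i,A}-c_i\|\le3\alpha_0$. Flipping a site outside $A$ thus changes $c_i$ by at most $6\alpha_0$.

Let $A_i$ be the intersection of all passing sets. It lies in the true closed neighborhood, and $c_i$ varies by at most $6d\alpha_0$ within each cell on $A_i$. Let $\hat c_i$ be $\bar c_{i,A_i}$ clipped to $[\delta,1]$, so that $\|\hat c_i-c_i\|\le\alpha$. Joining each $i$ to the other sites of $A_i$ produces a subgraph of the true graph, so the new rates are $(d,\delta)$-local. The search makes $O(n^{2d+1})$ comparisons. $\square$

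**Completion of the proof of Theorem 1.** Choose the parameters of Algorithm 2 for accuracy $\varepsilon/3$. Apply Lemma 3 on $[0,T_0]$, with $T_0$ an integer, $\alpha=\xi/(4nB)$ and failure probability $\zeta/8$. Condition on this initial segment. Then run Algorithm 2 with the estimated graph and rates, using windows that start in $[T_0,T-1]$.

The estimated dynamics need not be reversible. However, Lemma 2 and Propositions 1–5 do not use reversibility, so they apply to it. Only the probabilistic steps need to be checked again.

- A function $\sum_i\hat L_iw_i$ with $\|w_i\|\le B$ differs pointwise from $\sum_iL_iw_i$ by at most $2nB\alpha=\xi/2$. Lemma 1 for the true dynamics, at tolerance $\xi/2$, therefore controls its time average to within $\xi$.
- When the two dynamics are driven by the same marked clocks, they differ during a window with probability at most $2\tau n\alpha\le n\alpha/2$. The two expectations of $Z_R$ thus differ by at most $nB\alpha\le\xi/2$. The martingale bound at tolerance $\xi/2$ then gives the second regularity condition.

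The proof for known rates now shows that $h$ errs on at most an $\varepsilon/3$ fraction of $[T_0,T-1]$. If $T\ge3(T_0+1)/\varepsilon$, it follows that $\nu(h\ne f)\le2\varepsilon/3$ on all of $[0,T]$. This proves part 1.

For part 2, apply the second bound of Lemma 1 to $V=1\{h_g\ne f\}-\mu(h_g\ne f)$ for every $g\in\mathcal G$, where $h_g=1\{g\ge1/2\}$. Since $\log|\mathcal G|$ is polynomial, the condition $T\ge p\,t_{\rm rel}$ ensures that
$$|\nu(h_g\ne f)-\mu(h_g\ne f)|\le\varepsilon/3\quad\text{for all }g\in\mathcal G$$
with probability at least $1-\zeta/8$. Hence $\mu(h\ne f)\le\varepsilon$. The failure probabilities sum to less than $\zeta$. $\square$
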